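# THE GELATION TIME IN SMOLUCHOWSKI'S EQUATION IS THE BLOW-UP TIME OF THE SECOND MOMENT

Claude

*Autonomous unpublished manuscript*

For coagulation kernels of degree $1<\lambda\le2$ satisfying two mild bounds, we prove that Smoluchowski's equation begins to lose mass exactly when the second moment blows up. Hence the solution is unique up to the gelation time. The gel fraction is Hölder continuous at that time. In the corresponding stochastic coalescent, the largest particle passes from logarithmic to linear size at the same time. For power law initial masses, the largest subcritical particle is asymptotically an explicit multiple of the largest initial one.

**1. Introduction.** Smoluchowski's coagulation equation is the basic mean-field model of merging particles, and gelation, the escape of mass to particles of infinite size, is its phase transition. For background we refer to the survey by Aldous [2] and the book by Banasiak, Lamb and Laurençot [4].

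Let $K(i,j)\ge0$ be a symmetric kernel on the positive integers. The equation for the concentrations $c_k(t)$ of particles of mass $k$ is

$$c_k'=\frac12\sum_{i+j=k}K(i,j)c_ic_j-c_k\sum_{j\ge1}K(k,j)c_j,\qquad k\ge1.\tag{1.1}$$

A *solution* is a sequence of nonnegative, locally absolutely continuous functions for which the last series is locally integrable and (1.1) holds almost everywhere. Write $M_q(t):=\sum_kk^qc_k(t)$. We fix initial data with

$$M_1(0)=1,\qquad M_p(0)<\infty\quad\text{for some }p>2.\tag{1.2}$$

We assume that, for some $\lambda,b\in(1,2]$ and $\kappa_0,\kappa_1>0$,

$$K(i,j)\le\kappa_1i^{\lambda-1}j,\qquad i\le j,\tag{1.3}$$

$$K(i,j)\ge\kappa_0i^{\lambda},\qquad i\le j\le bi.\tag{1.4}$$

In particular, $K(i,j)\le\kappa_1ij$. These bounds hold for every continuous kernel that is homogeneous of degree $\lambda$ and has $K(1,1)>0$ and $K(1,y)=O(y)$. They cover the standard gelling kernels $(ij)^{\lambda/2}$ and $i^\alpha j^\beta+i^\beta j^\alpha$, where $\alpha,\beta\le1<\alpha+\beta$.

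There are two natural critical times. The first is provided by the following result of Norris [14, Theorem 2.1], which needs only $K(i,j)\le\kappa_1ij$ and $M_2(0)<\infty$.

(N) *There is a unique maximal solution with $M_2$ locally integrable. It is defined on an interval $[0,T_{\rm b})$ with $T_{\rm b}\ge1/(\kappa_1M_2(0))$, and it has $M_1\equiv1$. Every solution with the same initial data agrees with it before $T_{\rm b}$.*

Restarting at time $t$ gives $M_2(t)\ge1/(\kappa_1(T_{\rm b}-t))$, so $T_{\rm b}$ is the *blow-up time* of the second moment. The second critical time is the *gelation time*

$$T_{\rm g}:=\sup\{t:\text{some solution on }[0,t]\text{ has }M_1(t)=1\}.$$

Clearly $T_{\rm b}\le T_{\rm g}$. The two times are customarily identified in the physics literature; see, for example, Hendriks, Ernst and Ziff [10]. The mathematical theory has had to keep them apart. Jeon [13] and Escobedo, Mischler and Perthame [8] proved that gelation occurs for kernels of degree larger than 1. Uniqueness, however, is obtained in [14], and by Fournier and Laurençot [9], only until a moment blows up.

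Equality of the two times is classical for $K(i,j)=ij$. Norris [15] proved it for kernels comparable to $ij$, and Heydecker and Patterson [11] treated bilinear kernels. Aldous [1] studied a special family for which $M_\lambda$ satisfies a closed equation. To our knowledge the general question has remained open, even for $(ij)^{\lambda/2}$ with $1<\lambda<2$. The issue is whether there can be an intermediate phase with infinite second moment and no gel.

For real $x>0$, let

$$G_x(t):=1-\sum_{k<x}kc_k(t),\qquad g(t):=1-M_1(t),\qquad A(t):=\sup_{x\ge1}x^{\lambda-1}G_x(t).$$

Thus $g$ is the gel fraction, and $G_x$ is the mass at or above level $x$, gel included. Constants $C,C_1,C_2,\dots$ may depend on the kernel, on $p$ and on the initial data.

THEOREM 1.1. *Assume (1.2)–(1.4). Then $T_{\rm b}=T_{\rm g}<\infty$. Denote this time by $T$. There is exactly one solution on $[0,T)$, and $M_p$ is locally bounded there. Every solution defined beyond $T$ has $g(t)>0$ for all $t>T$. Moreover,*

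$$A(t)\le\frac{C}{T-t}\quad(t<T),\qquad\int_0^TA(t)\,dt=\infty.\tag{1.5}$$

REMARK 1.2. Since $A\le M_\lambda$ before $T$, every moment of order at least $\lambda$ is unbounded on $[0,T)$. If $\lambda<2$, the proof also works with $p=2$. Some condition like (1.3) is needed: for kernels such as $i^\beta+j^\beta$ with $\beta>1$, mass is lost immediately [7].

The functions $G_x(t)$ increase in $t$, so they have limits $G_x(T)$, and hence so do the $c_k$. The next theorem describes the critical state.

THEOREM 1.3. *Under the same assumptions, there is $\theta>0$ such that*

$$G_x(T)\le Cx^{-\theta},\qquad x\ge1.\tag{1.6}$$

*In particular, $M_1(T)=1$. Every solution defined on $[0,T+\varepsilon]$ satisfies*

$$0<g(T+\varepsilon)\le C\varepsilon^{\theta'},\qquad\theta':=\frac{\theta}{\theta+\lambda-1}.\tag{1.7}$$

By (1.5), the bound (1.6) fails for $\theta=\lambda-1$. We do not determine the best exponent, and we say nothing about uniqueness after $T$.

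In Section 4 we turn to the stochastic coalescent, or Marcus–Lushnikov process. We show that $T$ is a sharp threshold for a giant particle, and that the law of large numbers holds on the whole pre-gelation interval. For our kernels this answers questions raised by Aldous [1, 2]. Earlier work, including [3, 13, 16], gives conditions under which this process gels, with bounds on the time.

One step of our method has a parallel in Janson's study [12] of subcritical random graphs with power law degrees. He starts from a uniform power law tail bound and cuts a sum at a level above which terms are rare. The part below the cut is then estimated by integrating the tail bound. Here the tail bound is not assumed: we show that the absence of gel forces one. The cut is then made at a level that depends on the moment being estimated. Janson's separation of a few fat vertices from the rest is used in Section 4.3, which extends his formula for the largest component to general kernels.

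Three other ideas are borrowed. Lemma 2.1 is a flux estimate in the spirit of [8, 13] and of Riordan and Warnke [17, Lemma 4]. The logarithmic Gronwall step is like that of Beale, Kato and Majda [5]. Section 3 is a quantitative form of an observation in [17], that mass passing through many scales leaves some of itself behind at each.

**2. Proof of Theorem 1.1.** For any solution and any finitely supported $f$, (1.1) gives

$$\frac{d}{dt}\sum_kf(k)c_k=\frac12\sum_{i,j}K(i,j)c_ic_j\bigl(f(i+j)-f(i)-f(j)\bigr).\tag{2.1}$$

The function $k\mathbf 1[k<x]$ is subadditive. Hence $G_x(t)$ is nondecreasing in $t$, and so is $g=\lim_{x\to\infty}G_x$. In particular $M_1\le1$. Since $K(i,j)\le\kappa_1ij$, dominated convergence extends (2.1) to all bounded $f$.

LEMMA 2.1. *There is a constant $C_1$ with the following property. Let $x\ge1$, let $c$ be a solution on $[0,s+\tau]$, and suppose that $\varepsilon:=G_x(s)>0$. If $\tau\ge C_1/(x^{\lambda-1}\varepsilon)$, then $g(s+\tau)\ge\varepsilon/2$.*

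PROOF. Let $x_m:=b^mx$. Consider two particles with masses in $[x_m,x_{m+1})$. Their kernel is at least $\kappa_0x_m^\lambda$, and their combined mass is at least $2x_m\ge x_{m+1}$. The total concentration of such particles is at least $(G_{x_m}-G_{x_{m+1}})/(2x_m)$. Apply (2.1) with $f(k)=k\mathbf 1[k<x_{m+1}]$ and keep only these pairs. This gives

$$G_{x_{m+1}}'\ge\frac{\kappa_0}{4}x_m^{\lambda-1}\bigl(G_{x_m}-G_{x_{m+1}}\bigr)^2.\tag{2.2}$$

Put $\sigma:=(\lambda-1)/4$ and $\eta:=(1-b^{-\sigma})/4$, and define

$$\eta_m:=\eta b^{-\sigma m},\qquad\tau_m:=\frac{4}{\kappa_0x_m^{\lambda-1}\eta_m^2\varepsilon}.\tag{2.3}$$

Then $\sum_{m\ge0}\eta_m=1/4$ and $\sum_{m\ge0}\tau_m=C_1/(x^{\lambda-1}\varepsilon)$, which defines $C_1$.

Let $\alpha_m:=\varepsilon(1-\sum_{l<m}\eta_l)$, and suppose that $G_{x_m}$ has reached $\alpha_m$. As long as $G_{x_{m+1}}<\alpha_{m+1}$, the difference in (2.2) is at least $\eta_m\varepsilon$. So $G_{x_{m+1}}$ reaches $\alpha_{m+1}\le\varepsilon$ within a further time $\tau_m$. By induction, $G_{x_m}(s+\tau)\ge\alpha_m\ge\varepsilon/2$ for every $m$. Let $m\to\infty$. $\square$

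Taking $s=0$ and $x=1$ shows that $T_{\rm g}\le C_1$. Now let $c$ be any solution on $[0,t_1]$ with $g(t_1)=0$. Lemma 2.1 gives the power law tail bound

$$A(t)\le\frac{C_1}{t_1-t},\qquad t<t_1.\tag{2.4}$$

This bound alone does not make even $M_\lambda$ finite. We combine it with the evolution of a truncated moment.

For $q>1$ and $1\le R\le\infty$, let $\psi(y):=y\min(y,R)^{q-1}$. Then $\psi'(y)\le q\min(y,R)^{q-1}$ almost everywhere, and $\psi$ is linear on $[R,\infty)$. Together with (1.3), this gives, for $i\le j$,

$$K(i,j)\bigl(\psi(i+j)-\psi(i)-\psi(j)\bigr)\le D_q\,i^\lambda\mathbf 1[i<R]\,\psi(j),\tag{2.5}$$

where $D_q:=\kappa_1q2^{q-1}$.

Take $q=p$ and $R<\infty$, and let $\Psi:=\sum_k\psi(k)c_k$. Note that $\Psi\ge1$. The function $\psi(k)$ differs from $R^{p-1}k$ at only finitely many $k$, and mass is conserved. So (2.1) holds for $f=\psi$, and

$$\Psi'\le D_p\Psi\sum_{i<R}i^\lambda c_i.\tag{2.6}$$

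We cut the last sum at a level $y\ge1$. Below the cut we use the tail bound on each dyadic interval:

$$\sum_{i\le y}i^\lambda c_i\le\sum_{m\ge0:\,2^m\le y}2^{(m+1)(\lambda-1)}G_{2^m}\le2A(1+\log_2y).$$

Above the cut we use the moment itself:

$$\sum_{y<i<R}i^\lambda c_i\le y^{\lambda-p}\Psi.$$

Choose $y:=\Psi^{1/(p-\lambda)}$. Since $A\ge G_1=1$, (2.6) becomes

$$\Psi'\le C_2A\,\Psi(1+\log\Psi),$$

with $C_2$ independent of $R$. Integrating and letting $R\to\infty$, we obtain

$$1+\log M_p(t)\le\bigl(1+\log M_p(0)\bigr)\exp\Bigl(C_2\int_0^tA(s)\,ds\Bigr).\tag{2.7}$$

By (2.4) and (2.7), $M_p$, and hence $M_2$, is locally bounded on $[0,t_1)$. The maximality in (N) yields $t_1\le T_{\rm b}$. Thus $T_{\rm g}=T_{\rm b}$.

Uniqueness on $[0,T)$ now follows from (N), and $g(t)>0$ for $t>T$ by the definition of $T_{\rm g}$. Letting $t_1\uparrow T$ in (2.4) gives the first part of (1.5). The second part follows from (2.7), because $M_p\ge M_2\to\infty$ as $t\uparrow T$.

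**3. Proof of Theorem 1.3.** We use a smoothed version of $G_x$. Let

$$V_x:=1-\sum_k\min(k,x)c_k=g+\sum_k(k-x)_+c_k,$$

so that $\frac12G_{2x}\le V_x\le G_x$. Let also

$$B_x:=\sum_kk\min(k,x)^{\lambda-1}c_k\le x^{\lambda-1}.$$

For $i\le j$,

$$0\le\min(i,x)+\min(j,x)-\min(i+j,x)\le\min(i,x)\mathbf 1[j>x/2].$$

Moreover, $i^{\lambda-1}\min(i,x)\le i\min(i,x)^{\lambda-1}$. Hence (2.1) and (1.3) give, for every solution,

$$0\le V_x'\le\kappa_1G_{x/2}B_x\le\kappa_1x^{\lambda-1}.\tag{3.1}$$

Write $F_x:=G_x(T)$.

LEMMA 3.1. *There is a constant $J\ge4$ with the following property. If $0<\theta\le(\lambda-1)/2$, $x\ge1$ and*

$$H:=\sup_{1\le y\le x}(y/x)^\theta F_y,$$

*then $F_{Jx}\le(1-1/J)H$.*

PROOF. Since $F_1=1$, we have $H\ge x^{-\theta}$, and so $r:=Hx^{\lambda-1}\ge1$. For $t<T$, we have $G_y(t)\le H(x/y)^\theta$ when $0<y\le x$, and $G_y(t)\le H$ when $y\ge x$. Therefore, for $z\ge x$,

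$$B_z(t)=(\lambda-1)\int_0^zy^{\lambda-2}G_y(t)\,dy\le2Hz^{\lambda-1}.\tag{3.2}$$

If $F_{4x}<H/2$, the conclusion holds for any $J\ge4$. So assume that $F_{4x}\ge H/2$. Let $\delta:=\min(T,1/(32\kappa_1))$ and $s:=T-\delta/r\ge0$.

We first find mass near level $x$ at time $s$. By (3.1) and (3.2), $V_{2x}'\le4\kappa_1Hr$ on $[s,T)$. Thus

$$G_x(s)\ge V_{2x}(s)\ge\tfrac12F_{4x}-4\kappa_1\delta H\ge H/8.$$

On the other hand, (1.5) gives $G_{Dx}(s)\le C_1\delta^{-1}D^{1-\lambda}H$. This is at most $H/16$ for a suitable constant $D\ge1$. Consequently,

$$\sum_{x\le k<Dx}c_k(s)\ge\frac{H}{16Dx}.\tag{3.3}$$

We next show that a fixed fraction of these particles survives until time $T$. For $s\le t<T$, set

$$\mu(t):=\frac{e^{2\kappa_1r(T-t)}-1}{2x},\qquad\Phi(t):=\sum_{k\ge x}e^{-\mu(t)k}c_k(t).$$

Then $0\le\mu\le1/x$ and $-\mu'=\kappa_1r(1/x+2\mu)$.

Apply (2.1) to $e^{-\mu k}\mathbf 1[k\ge x]$. Discard the gains from pairs of masses that are both below $x$, or both at least $x$. Including the time dependence of $\mu$, we get

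$$\Phi'\ge\sum_{k\ge x}e^{-\mu k}c_k\Bigl(-\mu'k-\sum_{j\ge x}K(k,j)c_j-\sum_{j<x}K(k,j)c_j(1-e^{-\mu j})\Bigr).$$

For $j,k\ge x$, (1.3) gives $K(k,j)\le\kappa_1kjx^{\lambda-2}$, so the first inner sum is at most $\kappa_1kr/x$. By (3.2), the second is at most $\kappa_1k\mu B_x\le2\kappa_1k\mu r$. Hence $\Phi'\ge0$.

Let $J:=32De^D$. By (3.3), for $s\le t<T$,

$$\frac{2H}{Jx}=\frac{e^{-D}H}{16Dx}\le\Phi(s)\le\sum_{k\ge x}c_k(t)\le\frac{G_x(t)-G_{Jx}(t)}{x}+\frac{H}{Jx}.$$

Letting $t\uparrow T$ gives $F_{Jx}\le F_x-H/J\le(1-1/J)H$. The constants $\delta$, $D$ and $J$ do not depend on $x$ or $\theta$. $\square$

Choose $0<\theta\le(\lambda-1)/2$ so small that $J^\theta(1-1/J)\le1$, and let $S(x):=\sup_{1\le y\le x}y^\theta F_y$. The lemma gives $(Jx)^\theta F_{Jx}\le S(x)$ for all $x\ge1$. Hence $S(Jx)\le\max(S(J),S(x))$. By induction, $S(J^m)\le S(J)\le J^\theta$ for all $m$, which is (1.6).

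Finally, for a solution on $[0,T+\varepsilon]$, (3.1) yields

$$g(T+\varepsilon)\le V_x(T+\varepsilon)\le Cx^{-\theta}+\kappa_1x^{\lambda-1}\varepsilon.\tag{3.4}$$

For $\varepsilon\le1$, take $x=\varepsilon^{-1/(\theta+\lambda-1)}$. For $\varepsilon>1$ the upper bound in (1.7) is trivial. The lower bound is part of Theorem 1.1.

**4. Extensions to the stochastic coalescent.** Start with a deterministic collection of particles with positive integer masses and total mass $n$. Each pair of particles, with masses $i$ and $j$, merges at rate $K(i,j)/n$. Let $nX_k(t)$ be the number of particles of mass $k$ at time $t$, let $Z_q:=\sum_kk^qX_k$, and let $L(t)$ be the largest mass.

Limits are taken as $n\to\infty$, and *whp* means with probability tending to 1. The symbols $O_{\rm p}$ and $o_{\rm p}$ have their usual meaning. We keep (1.2)–(1.4) and assume that

$$X_k(0)\to c_k(0)\ \text{ for every }k,\qquad\sup_nZ_p(0)<\infty.\tag{4.1}$$

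These conditions imply $\sum_kk|X_k(0)-c_k(0)|\to0$. The convergence theorem of Norris [14, Section 4], for kernels bounded by $\kappa_1ij$, then gives

$$\sup_{s\le t}|X_k(s)-c_k(s)|\xrightarrow{\rm p}0\qquad\text{for every }k\text{ and }t<T_{\rm b}.\tag{4.2}$$

THEOREM 4.1. *Let $T$ be as in Theorem 1.1.*

(i) *If $t<T$, then $L(t)=O_{\rm p}(n^{1/p})$ and*

$$\sup_{s\le t}\sum_kk^2|X_k(s)-c_k(s)|\xrightarrow{\rm p}0.\tag{4.3}$$

*If also $\sup_n\sum_ke^{\xi k}X_k(0)<\infty$ for some $\xi>0$, then $L(t)\le C_t\log n$ whp, for some constant $C_t$.*

(ii) *If $t>T$, there is $\delta_t>0$ such that whp*

$$\delta_tn\le L(t)\le C(t-T)^{\theta'}n.$$

4.1. *Below the threshold.* Fix $t<T$. The moment $M_2$ is nondecreasing on $[0,T)$, since it is a positive combination of the $G_k$. Put $Q:=M_2(t)+1$ and

$$\zeta:=\inf\{s:Z_2(s)>Q\}.$$

By (2.5) with $R=\infty$, the drift of $Z_p$ is at most $D_pZ_\lambda Z_p$, which is at most $D_pQZ_p$ before $\zeta$. So $e^{-D_pQ(s\wedge\zeta)}Z_p(s\wedge\zeta)$ is a supermartingale, and

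$$\sup_{s\le t\wedge\zeta}Z_p(s)=O_{\rm p}(1).$$

We have $\sum_{k>R}k^2(X_k+c_k)\le R^{2-p}(Z_p+M_p)$. Together with (4.2), this proves (4.3) with $t$ replaced by $t\wedge\zeta$. On the event $\zeta\le t$ we have $Z_2(\zeta)>M_2(\zeta)+1$. Hence $\zeta>t$ whp, and (4.3) follows. Also $L(t)^p\le nZ_p(t)=O_{\rm p}(n)$.

For the logarithmic bound we compare with a subcritical random graph over short intervals, as Spencer and Wormald [18] do for bounded-size rules. Divide $[0,t]$ into equal intervals of length $h\le1/(4\kappa_1Q)$. We claim that at each division point $s$ there is a constant $\xi>0$ with

$$\sum_kke^{\xi k}X_k(s)=O_{\rm p}(1).\tag{4.4}$$

This holds at $s=0$, after decreasing $\xi$. Suppose it holds at a division point $s<t$. By (4.2), $\sum_kke^{\xi k}c_k(s)<\infty$. Moreover, for $2\xi'<\xi$, the sum $\sum_kk(e^{2\xi'k}-1)X_k(s)$ converges in probability to its counterpart for $c(s)$. That limit is $2\xi'M_2(s)+O(\xi'^2)$. We can therefore fix $\xi'>0$ such that whp

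$$\sum_kk(e^{2\xi'k}-1)X_k(s)\le4\xi'Q.\tag{4.5}$$

Condition on a configuration at time $s$ that satisfies (4.5), with masses $m_v$. Give each pair $v,w$ a Poisson clock of rate $\kappa_1m_vm_w/n$. When it rings and $v,w$ lie in distinct particles, of masses $i$ and $j$, merge these with probability $K(i,j)/(\kappa_1ij)$. This constructs the coalescent. Each particle at time $s+h$ lies within one component of the graph formed by the clocks that have rung.

The component of $v$ is dominated by a branching process in which an individual of type $v$ has a Poisson number, with mean $\kappa_1hm_vm_w/n$, of children of type $w$. Let $f_v^{(l)}$ be the expectation of $\exp(\xi'\times\text{total mass})$ for generations $0,\dots,l$. Then $f_v^{(0)}=e^{\xi'm_v}$. By induction and (4.5),

$$f_v^{(l+1)}=\exp\Bigl(\xi'm_v+\kappa_1hm_v\sum_w\frac{m_w}{n}\bigl(f_w^{(l)}-1\bigr)\Bigr)\le e^{2\xi'm_v}.$$

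Thus the conditional expectation of $\sum_kke^{\xi'k}X_k(s+h)$ is at most $\sum_v(m_v/n)e^{2\xi'm_v}\le1+4\xi'Q$. This proves (4.4) at $s+h$.

At time $t$, (4.4) gives $e^{\xi L(t)}=O_{\rm p}(n)$, which completes the proof of (i).

4.2. *Above the threshold.* Fix $t>T$. By (1.5), $A$ is unbounded on $[0,T)$. So we can choose $s<T$ and $x\ge1$ such that $\varepsilon:=G_x(s)/2$ satisfies

$$\frac{4C_1}{x^{\lambda-1}\varepsilon}\le\frac{t-T}{2}.$$

Define $x_m$, $\eta$, $\eta_m$ and $\tau_m$ as in Lemma 2.1, with this $\varepsilon$. Let $Y_m$ be the fraction of the mass in particles of mass at least $x_m$. Each $Y_m$ is nondecreasing in time, and $Y_0(s)\ge\varepsilon$ whp by (4.2).

We repeat the proof of Lemma 2.1, allowing extra losses at the last scales, where there are few particles. Let $\delta:=\eta\varepsilon/4$, and let $m^*$ be the largest $m$ with $x_m\le\delta n$. For $m<m^*$, put $\hat\eta_m:=\eta_m+\eta_{m^*-m}$. For $m\le m^*$, put

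$$\alpha_m:=\varepsilon\Bigl(1-\sum_{l<m}\hat\eta_l\Bigr)\ge\varepsilon/2.$$

Stage 0 begins at time $s$. Stage $m$ ends, and stage $m+1$ begins, as soon as $Y_{m+1}\ge\alpha_{m+1}$.

During stage $m$, at least $\hat\eta_m\varepsilon n/x_{m+1}$ particles have mass in $[x_m,x_{m+1})$. This number is at least 2, because $x_{m+1}\le2\delta nb^{-(m^*-m)}$ and $\hat\eta_m\ge\eta b^{-(m^*-m)}$. These particles therefore merge with each other at total rate at least

$$\rho_m:=\frac{\kappa_0x_m^\lambda}{n}\cdot\frac14\Bigl(\frac{\eta_m\varepsilon n}{2x_m}\Bigr)^2.$$

Each such merger raises $Y_{m+1}$ by at least $2x_m/n$. So the stage is over after at most

$$\nu_m:=\Bigl\lceil\frac{\varepsilon n}{2x_m}\Bigr\rceil\le\frac{\varepsilon n}{x_m}$$

of them.

By the strong Markov property, the total duration of the stages is stochastically dominated by a sum of independent gamma variables with shapes $\nu_m$ and rates $\rho_m$. Since $\nu_m/\rho_m\le4\tau_m$, this sum has mean at most $(t-T)/2$. Its variance is at most $\sum_{m<m^*}16\tau_m^2/\nu_m$. This tends to 0 by dominated convergence, since $\nu_m\to\infty$ for each fixed $m$.

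Hence whp all stages are complete by time $t$. Then $Y_{m^*}(t)>0$, and $L(t)\ge x_{m^*}>\delta n/2$.

For the upper bound, fix $x\ge1$ and let $\widehat V:=1-\sum_k\min(k,x)X_k$. This process is nondecreasing and has jumps of size at most $x/n$. As in (3.1), its drift is at most $\kappa_1x^{\lambda-1}$. Its martingale part therefore has variance $O(1/n)$ on bounded intervals.

Choose $s<T$ with $t-s\le2(t-T)$. By (4.2) and (1.6),

$$\frac{L(t)}{n}\le\widehat V(t)+\frac xn\le Cx^{-\theta}+2\kappa_1x^{\lambda-1}(t-T)+o_{\rm p}(1).$$

Choosing $x$ as after (3.4) completes the proof of Theorem 4.1. $\square$

4.3. *Power law initial masses.* Let $\Delta:=L(0)$ be the largest initial mass.

THEOREM 4.2. *Suppose in addition that $\sum_{j\ge k}X_j(0)=O(k^{1-\gamma})$, uniformly in $n$ and $k$, for some $\gamma>3$. Suppose also that $a(i):=\lim_{j\to\infty}K(i,j)/j$ exists for every $i$. Then, for every $t<T$,*

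$$L(t)=\Lambda(t)\Delta+o_{\rm p}(n^{1/(\gamma-1)}),\qquad\Lambda(t):=\exp\Bigl(\int_0^t\sum_i i\,a(i)c_i(s)\,ds\Bigr).$$

REMARK 4.3. For $K(i,j)=ij$ we get $\Lambda(t)=1/(1-\nu)$ with $\nu=tM_2(0)$, which is the factor in Janson's theorem [12]. For $(ij)^{\lambda/2}$ with $\lambda<2$ we get $\Lambda\equiv1$. For that kernel, the largest initial particle does not grow to first order at any time before gelation.

PROOF OF THEOREM 4.2. Let $N:=n^{1/(\gamma-1)}$, so that $\Delta=O(N)$, and fix $\varepsilon>0$. Following [12], call an initial particle *fat* if its mass is at least $\varepsilon N$. There are $O(\varepsilon^{1-\gamma})$ fat particles.

Let $W(s)$ be the sum of the $\gamma$th powers of the masses of those particles at time $s$ that contain no fat particle. The tail bound gives

$$W(0)\le Cn\sum_{k<\varepsilon N}k^{\gamma-1}k^{1-\gamma}\le C\varepsilon N^\gamma.$$

Mergers involving a fat particle cannot increase $W$. By (2.5), the drift of $W$ before $\zeta$ is thus at most $D_\gamma QW$. Recall that $\zeta>t$ whp. Markov's inequality shows that, for any $\varepsilon'>0$, with probability at least $1-C_t\varepsilon/\varepsilon'^\gamma-o(1)$, every particle at time $t$ containing no fat particle has mass at most $\varepsilon'N$.

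Next let $m(s)\ge\varepsilon N$ be the mass of the particle containing a given fat one. The drift of $\log m$ is

$$\sum_iK(i,m)\Bigl(X_i-\frac{\mathbf 1[i=m]}{n}\Bigr)\log\Bigl(1+\frac im\Bigr).$$

The $i$th term lies between 0 and $\kappa_1i^2X_i$. For fixed $i$, $K(i,m)\log(1+i/m)\to i\,a(i)$ as $m\to\infty$. So, by (4.3), the drift converges in probability, uniformly on $[0,t]$, to $\sum_i i\,a(i)c_i(s)$.

Since $\log^2(1+u)\le u\min(1,u)$, the predictable quadratic variation of the martingale part grows at rate at most

$$\kappa_1\sum_ii^2X_i\min\Bigl(1,\frac{i}{\varepsilon N}\Bigr).$$

By (4.3), this tends to 0 in probability, uniformly on $[0,t]$. Hence the martingale part is $o_{\rm p}(1)$, and

$$m(t)=(1+o_{\rm p}(1))\Lambda(t)m(0).$$

This holds simultaneously for the boundedly many fat particles. If there are none, then $\Delta<\varepsilon N$. In either case,

$$|L(t)-\Lambda(t)\Delta|\le\bigl(\varepsilon'+\Lambda(t)\varepsilon\bigr)N+o_{\rm p}(N)$$

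outside an event of probability $C_t\varepsilon/\varepsilon'^\gamma+o(1)$. Let first $\varepsilon\to0$ and then $\varepsilon'\to0$. $\square$

## REFERENCES

[1] Aldous, D. J. (1998). Emergence of the giant component in special Marcus–Lushnikov processes. *Random Structures Algorithms* **12** 179–196.

[2] Aldous, D. J. (1999). Deterministic and stochastic models for coalescence (aggregation and coagulation): A review of the mean-field theory for probabilists. *Bernoulli* **5** 3–48.

[3] Andreis, L., Iyer, T. and Magnanini, E. (2023). Gelation in cluster coagulation processes. Preprint.

[4] Banasiak, J., Lamb, W. and Laurençot, Ph. (2019). *Analytic Methods for Coagulation-Fragmentation Models*. CRC Press.

[5] Beale, J. T., Kato, T. and Majda, A. (1984). Remarks on the breakdown of smooth solutions for the 3-D Euler equations. *Comm. Math. Phys.* **94** 61–66.

[7] Carr, J. and da Costa, F. P. (1992). Instantaneous gelation in coagulation dynamics. *Z. Angew. Math. Phys.* **43** 974–983.

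[8] Escobedo, M., Mischler, S. and Perthame, B. (2002). Gelation in coagulation and fragmentation models. *Comm. Math. Phys.* **231** 157–188.

[9] Fournier, N. and Laurençot, Ph. (2006). Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels. *J. Funct. Anal.* **233** 351–379.

[10] Hendriks, E. M., Ernst, M. H. and Ziff, R. M. (1983). Coagulation equations with gelation. *J. Stat. Phys.* **31** 519–563.

[11] Heydecker, D. and Patterson, R. I. A. (2019). Bilinear coagulation equations. Preprint.

[12] Janson, S. (2008). The largest component in a subcritical random graph with a power law degree distribution. *Ann. Appl. Probab.* **18** 1651–1668.

[13] Jeon, I. (1998). Existence of gelling solutions for coagulation-fragmentation equations. *Comm. Math. Phys.* **194** 541–567.

[14] Norris, J. R. (1999). Smoluchowski's coagulation equation: Uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent. *Ann. Appl. Probab.* **9** 78–109.

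[15] Norris, J. R. (2000). Cluster coagulation. *Comm. Math. Phys.* **209** 407–435.

[16] Rezakhanlou, F. (2013). Gelation for Marcus–Lushnikov process. *Ann. Probab.* **41** 1806–1830.

[17] Riordan, O. and Warnke, L. (2012). Achlioptas process phase transitions are continuous. *Ann. Appl. Probab.* **22** 1450–1464.

[18] Spencer, J. and Wormald, N. (2007). Birth control for giants. *Combinatorica* **27** 587–628.
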